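# Commuting entire functions have the same Julia set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that commuting transcendental entire functions have the same Julia set, answering a question of Baker. The same holds for transcendental meromorphic functions. More generally, every entire semiconjugacy between transcendental entire functions pulls back Julia set to Julia set. This follows from a structure theorem for such semiconjugacies. We also construct commuting transcendental entire functions such that no iterate of one is algebraically related to an iterate of the other.

## 1. Introduction

Write $f^n$ for the $n$-th iterate of $f$ and $J(f)$ for its Julia set. Fatou and Julia proved that commuting rational maps of degree at least two have the same Julia set. Baker [2] asked whether this holds for transcendental entire functions. The best previous general results are the following.

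* Bergweiler and Hinkkanen [5] proved it when the fast escaping sets lie in the Julia sets. They also obtained the conclusion of Theorem A below under a hypothesis that holds if $f$ has no wandering domains.
* Benini, Rippon and Stallard [3] proved it when neither function has a simply connected fast escaping wandering domain.
* For functions with poles, Tsantaris [15] proved it outside the class $\mathcal P$ of functions whose only pole is an omitted value. Ferreira [8] treated $\mathcal P$, again excluding simply connected fast escaping wandering domains.

The surveys [6, 11] describe the open problem and further special cases. We remove all these restrictions.

**Theorem A.** *Let $f,h$ be transcendental entire functions, and let $g$ be a nonconstant entire function with $g\circ f=h\circ g$. Then $J(f)=g^{-1}(J(h))$.*

**Corollary.** *Commuting transcendental entire functions have the same Julia set. So do commuting transcendental meromorphic functions, and commuting transcendental self-maps of $\mathbb C^*$.*

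As in [8], meromorphic functions commute if at each point the two compositions are equal or both undefined.

We deduce Theorem A from the following result. Apart from identifications that are eventually made by $f$ itself, a semiconjugacy comes from a power, the exponential or the cosine. This is a transcendental analogue of a theorem of Pakovich on rational maps [14].

**Theorem B.** *In the setting of Theorem A there are $X\in\{\mathbb C,\mathbb C^*\}$ and holomorphic maps $q:\mathbb C\to X$, $G:X\to\mathbb C$, $f_1:X\to X$, with $g=G\circ q$ and $q\circ f=f_1\circ q$, such that:*

1. *If $q(x)=q(y)$, then $f^n(x)=f^n(y)$ for some $n$.*
2. *There are holomorphic maps $\sigma:\mathbb C\to X$ and $\tilde f:\mathbb C\to\mathbb C$ with $\sigma\circ\tilde f=f_1\circ\sigma$, such that $G\circ\sigma$ is $z^e$ for an integer $e\ge1$, or $\exp z$, or $\cos z$, followed by an affine map.*

For a large class of $f$, Ng [13] showed that every nonlinear entire function commuting with $f$ has the form $af^n+b$. The Corollary cannot be explained by any relation of this kind in general.

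**Theorem C.** *There are an irrational $\theta>0$ and transcendental entire functions $f_t$, indexed by the positive elements of $\mathbb Z+\theta\mathbb Z$, such that $f_s\circ f_t=f_{s+t}$.*

Thus $f_1$ and $f_\theta$ commute, and for all $m,n\geq1$ one of $f_1^m$, $f_\theta^n$ is a transcendental entire function of the other.

**Method.** The main step, Theorem 7, says that sufficiently many rapidly growing solutions of $g\circ F_1=\dots=g\circ F_k$ have an extremely small Wronskian. We apply it to $F_j=f^n\circ x_j$, where the $x_j$ are branches of $g^{-1}$. It follows that finitely many branches of $G^{-1}$ determine all the others. So $G$ has a Galois closure, and by the Schwarz lemma this surface is not hyperbolic.

The use of subharmonic limits follows Eremenko and Sodin. The use of commutators of maps close to translations is in the spirit of Zassenhaus and Ghys.

**Standard facts.** The Julia set of a transcendental entire function is perfect and contains a nondegenerate continuum [1]. If an open set $V$ meets the Julia set of a nonlinear entire $f$, then every point, with at most one exception, lies in $f^n(V)$ for all large $n$. We also use the following theorem.

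> **Bergweiler's theorem [4].** If $F$ is nonlinear and entire, $\varphi$ is a holomorphic self-map of $\mathbb C^*$, and $\exp\circ F=\varphi\circ\exp$, then $J(F)=\exp^{-1}(J(\varphi))$.

**Conventions.** Put $\mathbb D_r=\{|z|<r\}$ and $\mathbb D=\mathbb D_1$, and let $M(r,\cdot)$ denote the maximum modulus. In Sections 2 and 3 we often suppress the sequence index $n$. Convergence and the symbols $o,O$ are locally uniform as $n\to\infty$.

## 2. Symmetries close to translations

A *symmetry* of a function $H$ is a holomorphic map $a$ with $H\circ a=H$ wherever both sides are defined.

**Lemma 1.** *Let $H_n$ be nonconstant and holomorphic in $\mathbb D$, with symmetries $a_n(z)=z+\varepsilon_n(1+o(1))$ on $\mathbb D$, where $0<\varepsilon_n\to0$. Then there are univalent maps $\xi_n\to\mathrm{id}$ on $\mathbb D_{1/2}$ with the following property. If symmetries $b_n$ converge on $\mathbb D$ to $z+\tau$, where $\tau\in[-\frac18,\frac18]$, then there are constants $\tau_n$ such that, for every $m$,*
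$$\xi_n\circ b_n=\xi_n+\tau_n+O(\varepsilon_n^m)\quad\text{on }\mathbb D_{1/4}.$$

*Proof.* We use the quasiconformal construction of Fatou coordinates familiar from the work of Douady, Lavaurs and Shishikura. Put
$$\phi(x+iy)=iy+\frac{x}{\varepsilon}\,\bigl(a(iy)-iy\bigr),\qquad 0\le x\le\varepsilon .$$
Extend $\phi$ to the square $|x|,|y|<\frac23$ by $\phi(z+\varepsilon)=a(\phi(z))$. Since $a'=1+o(\varepsilon)$ and $O(1/\varepsilon)$ steps are needed, $D\phi\to I$ uniformly. Hence $\phi$ is quasiconformal, and its Beltrami coefficient is $\varepsilon$-periodic and tends to $0$.

Extend this coefficient periodically to the strip $|y|<\frac23$, and by zero elsewhere. Let $\chi$ be the corresponding quasiconformal homeomorphism of $\mathbb C$ fixing $0$ and $\varepsilon$. It conjugates $z+\varepsilon$ to a fixed-point-free affine map, so $\chi(z+\varepsilon)=\chi(z)+\varepsilon$. In particular $\chi$ fixes $\varepsilon\lfloor1/\varepsilon\rfloor$, so $\chi\to\mathrm{id}$. Thus $\xi=\chi\circ\phi^{-1}$ is conformal, $\xi\to\mathrm{id}$, and $\xi\circ a=\xi+\varepsilon$.

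The function $K=H\circ\xi^{-1}$ extends to an $\varepsilon$-periodic function on $|y|<\frac12$. Let $\mathfrak m(y)=\max_x|K(x+iy)|$. Then $\log\mathfrak m$ is convex, and by the maximum principle it is constant on no interval. So $\mathfrak m$ is strictly monotone on $(0,\frac12)$ or on $(-\frac12,0)$. Accordingly let $\Delta$ be the disc of radius $\frac1{16}$ about $i/8$ or $-i/8$.

The map $\beta=\xi\circ b\circ\xi^{-1}$ is a symmetry of $K$. Put $\psi=\operatorname{Im}(\beta-\mathrm{id})$. Call $z$ *maximal* if $|K(z)|=\mathfrak m(\operatorname{Im}z)$. Since $\beta'\to1$, each disc of radius $\varepsilon$ in $\Delta$ contains a maximal point $z$ and a point $z'$ with $\beta(z')$ maximal. Then
$$\mathfrak m(\operatorname{Im}\beta(z))\ge\mathfrak m(\operatorname{Im}z),\qquad \mathfrak m(\operatorname{Im}\beta(z'))\le\mathfrak m(\operatorname{Im}z').$$
So $\psi(z)\psi(z')\le0$, and the harmonic function $\psi$ has a zero in each such disc.

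The gradient estimate now gives $\sup_{\Delta_1}|\psi|\le C\varepsilon\sup_{\Delta_2}|\psi|$ for fixed discs $\Delta_1\Subset\Delta_2\Subset\Delta$. Iterating, we get $\psi=O(\varepsilon^m)$, and hence $\beta'-1=O(\varepsilon^m)$, in $\Delta$ for every $m$. By the two-constants theorem the latter estimate holds on $\mathbb D_{1/3}$ for every $m$. Integrating proves the lemma. ∎

For the rest of this section let $g$ be nonconstant and entire, let $\lambda_n\in\mathbb C^*$, and put $H_n(t)=g(\lambda_ne^t)$. The set
$$E_n=\{t:|H_n(t)|=M(|\lambda_ne^t|,g)\}$$
meets every closed vertical segment of length $2\pi$. Since $M(r,g)$ is strictly increasing,
$$t\in E_n,\quad H_n(t')=H_n(t)\quad\Longrightarrow\quad\operatorname{Re}t'\ge\operatorname{Re}t.\tag{1}$$

We consider sequences of functions holomorphic on discs that exhaust $\mathbb C$. Such a sequence $s$ is *admissible* if $s\to i\theta$ for some $\theta\in[0,2\pi]$ and $S(t)=t+s(t)$ is a symmetry of $H_n$. A sequence *has exponent $\mu$* if it equals $c_n(e^{\mu t}+o(1))$ with constants $c_n\ne0$.

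**Lemma 2.** *If $s$ is admissible and $s'$ has exponent $\mu$, then $|\mu|\ge\frac13$.*

*Proof.* By (1), $\operatorname{Re}s\ge0$ on $E_n$ and $\operatorname{Re}s\le0$ on $S^{-1}(E_n)$. So any fixed disc of radius $4$ contains a zero of $\operatorname{Re}s$ for large $n$. Along a subsequence, $\operatorname{Re}s/|c_n|$ therefore converges to a function
$$c+\operatorname{Re}\Bigl(\omega\int_0^te^{\mu\zeta}\,d\zeta\Bigr),\qquad|\omega|=1,$$
that has a zero in every closed disc of radius $4$. This is impossible for $\mu=0$. If $0<|\mu|<\frac13$, then $\pi/|\mu|>9$ and the function is positive on a half-strip of width $9$, which is also impossible. ∎

For $l\ge0$ put $P_l=\prod_{\nu=-l}^{l}\bigl(\frac d{dt}-\nu\bigr)$. Its kernel is spanned by the $e^{\nu t}$ with $|\nu|\le l$.

**Lemma 3.** *Let $m\ge1$ and $0<\varepsilon_n\to0$. Let $(s_j)$ be a finite family of admissible sequences with $s_j'=O(\varepsilon)$. Suppose that each $P_ms_j$ either is $O(\varepsilon^m)$ or has an exponent of modulus at most $m$. Then, along a subsequence and on a fixed disc about $0$, the functions $e^{S_j}$ lie within $O(\varepsilon^m)$ of a space of holomorphic functions of dimension at most $3m^2$. The space may depend on $n$.*

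*Proof.* **Case 1: $P_ms_j=O(\varepsilon^m)$ for all $j$.** Solving this differential equation gives $s_j=c_j+p_j+O(\varepsilon^m)$. Here $c_j$ is a bounded constant and $p_j$ is a combination of the $e^{\nu t}$ with $0<|\nu|\le m$. Since $s_j'=O(\varepsilon)$, we have $p_j=O(\varepsilon)$. Thus
$$e^{S_j}=e^{t+c_j}\sum_{l<m}\frac{p_j^l}{l!}+O(\varepsilon^m),$$
and the main terms lie in a space of dimension at most $2m^2+1$.

**Case 2: some $s=s_j$ satisfies $P_ms=c_n(e^{\mu t}+o(1))$ with $|\mu|\le m$.** Here $c_n=O(\varepsilon)$, because $s'=O(\varepsilon)$. The equation $P_my=e^{\mu t}$ has a solution $y=Ce^{\mu t}$ if $\mu\notin\mathbb Z$, and $y=Cte^{\mu t}$ if $\mu\in\mathbb Z$. In both cases $y(t+2\pi i)-y(t)$ is a nonzero multiple of $e^{\mu t}$.

We have $s=p+c_n(y+o(1))$ with $p\in\ker P_m$. Since $p$ and $H_n$ are $2\pi i$-periodic, the commutator $a(t)=S(S^{-1}(t)+2\pi i)-2\pi i$ is a symmetry of $H_n$, and along a subsequence
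$$a(t)=t+\kappa_n(\omega e^{\mu t}+o(1)),\qquad0<\kappa_n=O(\varepsilon),\quad|\omega|=1.\tag{2}$$

Let $t_*$ be a subsequential limit of points of $E_n$. Every vertical line contains such a point. Apply (1) to $a^{\pm1}$ and to $S_j^{-1}\circ a^{\pm1}\circ S_j$, where $s_j\to i\theta_j$. This gives
$$\operatorname{Re}(\omega e^{\mu t_*})=0,\qquad\operatorname{Re}(\omega e^{\mu(t_*+i\theta_j)})=0\quad\text{for all }j.\tag{3}$$

Suppose $\mu=0$. Then $\omega=\pm i$. Apply Lemma 1 to $a$ in the coordinate $z=t/(200\omega)$, taking for $b$ both $S$ and $t+2\pi i$. It shows that these two maps commute near $0$ up to $O(\kappa_n^2)$, contradicting (2).

A nonzero imaginary $\mu$ is excluded by the first equation in (3), since $\operatorname{Re}t_*$ is arbitrary. Hence $\operatorname{Re}\mu\ne0$. By (3), $\theta_j\operatorname{Re}\mu\in\pi\mathbb Z$, so the $\theta_j$ take at most $2m+1$ values.

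Now apply Lemma 1 to $a$ near $0$, in a positive multiple of the coordinate $\xi_\infty(t)=\bar\omega\int_0^te^{-\mu\zeta}d\zeta$. After undoing the scaling we obtain univalent maps $\xi\to\xi_\infty$ near $0$. Fix an index $j_0$. For each $j$ with $\theta_j=\theta_{j_0}$, the symmetry $b=S_{j_0}^{-1}\circ S_j$ tends to the identity, so
$$\xi\circ b=\xi+\tau_j+O(\varepsilon^m).$$
Differentiating and using $b'=1+O(\varepsilon)$ gives $\xi'(b(0))-\xi'(0)=O(\varepsilon)$. As $\xi_\infty''(0)\ne0$, we get $b(0)=O(\varepsilon)$, and hence $\tau_j=O(\varepsilon)$. With $\Psi=\exp\circ S_{j_0}\circ\xi^{-1}$, Taylor's formula gives
$$e^{S_j}=\sum_{l<m}\frac{\tau_j^l}{l!}\,\Psi^{(l)}\circ\xi+O(\varepsilon^m).$$
Each value of $\theta_j$ thus requires at most $m$ dimensions, and $m(2m+1)\le3m^2$. ∎

## 3. The Wronskian estimate

A sequence of subharmonic functions that is locally uniformly bounded above has a subsequence that either tends to $-\infty$ locally uniformly or converges in $W^{1,1}_{\rm loc}$ to a subharmonic function [10, §3.2]. Recall also that the gradient of a $W^{1,1}_{\rm loc}$ function vanishes almost everywhere on each level set.

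**Lemma 4.** *Let $\Phi_n$ be holomorphic, let $T_n\to\infty$, and suppose $v_n=T_n^{-1}\log|\Phi_n|\to v$ in $W^{1,1}_{\rm loc}$. Along a subsequence, for almost every $z$, we have $v_n(z)\to v(z)$ and*
$$\Phi_n(z+\zeta/T_n)/\Phi_n(z)\to e^{2\partial v(z)\zeta}\qquad(\zeta\in\mathbb C).$$

*Proof.* Fix a compact set $Q$ and $R>0$. The Riesz measures of $v_n$ are locally bounded, so $\Phi_n$ has $O(T_n)$ zeros near $Q$. The points of $Q$ within $R/T_n$ of a zero therefore have area $O(1/T_n)$. Also
$$\int_Q\int_{\mathbb D_R}|\partial v_n(z+\zeta/T_n)-\partial v(z)|\,dA(\zeta)\,dA(z)\to0 .$$
Along a subsequence, for almost every $z\in Q$, the function $2\partial v_n(z+\zeta/T_n)$ is thus eventually holomorphic in $\mathbb D_R$ and tends to $2\partial v(z)$. It is the logarithmic derivative of $\zeta\mapsto\Phi_n(z+\zeta/T_n)$. A diagonal argument finishes the proof. ∎

Put $B=\mathbb D_{3/4}$.

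**Lemma 5.** *Given $C,\eta>0$, there is $\delta>0$ such that, for all subharmonic $u,v$ on $\mathbb D_{7/8}$ with $0\le u\le C$ and $v\le C$, the set*
$$\{z\in B:\ |v-u|\le\delta,\ |\nabla(v-u)|\ge\eta\}$$
*has area at most $\eta$.*

*Proof.* Otherwise take counterexamples $u_n,v_n$ with $\delta_n\to0$. No subsequence of $v_n$ tends to $-\infty$. So we may assume that $u_n,v_n$ converge to subharmonic $u,v$ almost everywhere, together with their gradients. The points that lie in infinitely many of the displayed sets have area at least $\eta$. At almost all of them $v=u$ and $\nabla(v-u)\ne0$, which is impossible. ∎

From now on $g$ is nonconstant and entire, and we consider sequences of holomorphic functions satisfying
$$g\circ F_{1,n}=\dots=g\circ F_{k,n}.\tag{4}$$
Let $W_n$ be their Wronskian, and put $U_n=\log\max(e,|F_{1,n}|,\dots,|F_{k,n}|)$. Write $\langle u\rangle_D$ for the area mean of $u$ over $D$. Let $B^\pm\subset B$ be the discs of radius $\frac18$ about $\pm\frac58$, and put $\ell(u)=\langle u\rangle_{B^+}-\langle u\rangle_{B^-}$.

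**Proposition 6.** *For each $C$ there is $k$ such that no sequence (4) on $\mathbb D$ satisfies*
$$T_n:=\ell(U_n)\to\infty,\qquad\langle U_n\rangle_{\mathbb D}\le CT_n,\qquad\langle\log|W_n|\rangle_{B^+}\ge-CkT_n.$$

*Proof.* Suppose that such a sequence exists. The constants $C_1,C_2,\eta,\delta$ below depend only on $C$. We choose an integer $m\geq 1$, and then $k$, at the end.

**Step 1: limits.** We have $U_n\le C_1T_n$ on $\mathbb D_{15/16}$. Pass to a subsequence along which
$$T_n^{-1}\log|F_{j,n}|\to u_j,\qquad T_n^{-1}U_n\to u=\max(0,u_1,\dots,u_k),\qquad T_n^{-1}\log|W_n|\to w,$$
allowing $u_j\equiv-\infty$.

The nonnegative subharmonic functions with $\langle u\rangle_{\mathbb D}\le C$ and $\ell(u)=1$ form a compact subset of $W^{1,1}(B)$ containing no constant. So there is $\eta>0$ such that
$$A=\{z\in B:|\nabla u|\ge\eta\}$$
has area at least $\eta$.

By Cauchy's estimates $w/k\le C_1$ on $\mathbb D_{7/8}$, while $\langle w/k\rangle_{B^+}\ge-C$. By compactness, the norm of $w/k$ in $L^1(B)$ is bounded in terms of $C$. Hence $w\ge-C_2k$ on $B$ outside a set of area at most $\eta/4$.

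Put $s_j=\log(F_j/F_1)$, and interpret $d/dt$ as $(F_1/F_1')\,d/dz$. Induction on the order of differentiation shows that
$$P_ls_j=\frac{N_{j,l}}{\bigl(F_j\,(F_1')^2\bigr)^{2l+1}},\tag{5}$$
where $N_{j,l}$ is a universal homogeneous polynomial of degree $3(2l+1)$ in $F_1,F_j$ and their derivatives. For $l\in\{0,m\}$ we may assume that on $\mathbb D_{7/8}$
$$\frac{\log|N_{j,l}|}{3(2l+1)T_n}\to v_{j,l}\le C_1,$$
where $v_{j,l}$ is subharmonic or identically $-\infty$.

Take $\delta$ from Lemma 5 for the constants $C_1$ and $\eta/20$. Let $Z_j$ be the union of the resulting sets for the pairs $(u,v_{j,0})$ and $(u,v_{j,m})$. Its area is at most $\eta/10$. The points lying in more than half of the $Z_j$ thus have area at most $\eta/5$.

We can therefore fix $z\in A$ with the following properties:

* $w(z)\ge-C_2k$, and $z\notin Z_j$ for at least $k/2$ indices $j$, which we call *good*;
* Lemma 4 holds at $z$ for each of $F_j,N_{j,l},W$ whose limit is not identically $-\infty$;
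* $u(z)>0$, and $\nabla u_j(z)=\nabla u(z)$ whenever $u_j(z)=u(z)$.

**Step 2: rescaling at $z$.** Let $\nu=2\partial u(z)\ne0$, and choose $j$ with $u_j(z)=u(z)$. Then
$$F_j(z+\zeta/T_n)=F_j(z)(e^{\nu\zeta}+o(1)).\tag{6}$$
So at some bounded $\zeta$, the value of $F_j$ is a maximum modulus point of $g$ on the circle of radius $|F_j(z)|$. By (4), every $F_i$ has modulus at least $|F_j(z)|$ there. By Lemma 4 this forces $u_i(z)=u(z)$.

Hence (6) holds for all $j$. Each ratio $F_i/F_j$ is then asymptotic to its value at $z$, and the same argument gives $\liminf|F_i(z)/F_j(z)|\ge1$ for all $i,j$. So these moduli tend to $1$.

The function $t=\log(F_1/F_1(z))=\nu\zeta+o(1)$ is a coordinate on discs that exhaust the plane. Along a subsequence, the $s_j$ are admissible as functions of $t$, with $\lambda_n=F_{1,n}(z)$. Moreover $F_j=\lambda_ne^{S_j}$.

**Step 3: the hypotheses of Lemma 3.** Put $\varepsilon=e^{-\delta T_n}$. Let $j$ be good, let $l\in\{0,m\}$, and write $v=v_{j,l}$. We claim that
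$$P_ls_j=O(\varepsilon^{2l+1}),\quad\text{or}\quad P_ls_j\text{ has an exponent }\mu\text{ with }|\mu|<\tfrac{2l+1}3.\tag{7}$$
If $v\equiv-\infty$, the first alternative follows from (5) and (6). Otherwise (5), (6) and Lemma 4 give $P_ls_j=c_n(e^{\mu t}+o(1))$, where
$$\frac{\log|c_n|}{T_n}\to3(2l+1)(v-u)(z),\qquad\mu=3(2l+1)\frac{\partial(v-u)(z)}{\partial u(z)}.$$
Since $s_j$ tends to a constant, $c_n\to0$, so $v(z)\le u(z)$. If $|\mu|\ge(2l+1)/3$, then $|\nabla(v-u)(z)|\ge\eta/9$. As $z\notin Z_j$, this implies $(v-u)(z)<-\delta$. This proves (7).

For $l=0$, Lemma 2 excludes the second alternative, so $s_j'=O(\varepsilon)$. For $l=m$, (7) gives the remaining hypothesis of Lemma 3 for the good indices.

**Step 4: the determinant.** The Wronskian matrix of $e^{S_1},\dots,e^{S_k}$ at $t=0$ has bounded entries. By Lemma 3, at least $k/2$ of its columns lie within $O(\varepsilon^m)$ of a subspace of dimension at most $3m^2$. Its determinant is therefore $O(\varepsilon^{m(k/2-3m^2)})$.

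To obtain $W_n(z)$ we multiply this determinant by $\lambda_n^k(dt/dz)^{k(k-1)/2}$, where $dt/dz=O(T_n)$. Consequently
$$-C_2k\le w(z)\le C_1k-\delta m\,(k/2-3m^2).$$
This is false if $\delta m>4(C_1+C_2)$ and $k\ge12m^2$. ∎

**Theorem 7.** *There is an absolute integer $k$ with the following property. Consider a sequence (4) on $\mathbb D_\varrho$, where $0<\varrho\le\infty$. Let $I_n(r)$ and $L_n(r)$ be the means of $U_n$ and $\log|W_n|$ over $|z|=r$. Suppose that for each $r<\varrho$ there is $r'<\varrho$ with $I_n(r')/I_n(r)\to\infty$. Then*
$$L_n(r/2)/I_n(r)\to-\infty\qquad(0<r<\varrho).$$

*Proof.* Fix $r$ and $r'$. After scaling, $r<r'<1<\varrho$. Put $\alpha=4/r\geq 4$. Let $r_n$ maximize $I_n(x)(1-x)^\alpha$ on $[0,1]$, and put
$$\Lambda_n=I_n(r_n),\qquad\rho_n=2(1-r_n)/\alpha\le r/2 .$$
Since $\Lambda_n\ge(1-r')^\alpha I_n(r')$, we have $\Lambda_n/I_n(r)\to\infty$. In particular $\Lambda_n\to\infty$, and $r_n>r$ for large $n$. Maximality also gives
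$$I_n(r_n+\rho_n)\le16\Lambda_n,\qquad I_n(r_n-\rho_n/2)\le\Lambda_n/2,\qquad\Lambda_n(1-r_n)^\alpha\ge1.$$
The last inequality shows that $\log\rho_n=o(\Lambda_n)$.

It suffices to prove $L_n(r/2)<-k\Lambda_n$ for large $n$. Suppose this fails along a subsequence. Substitute $z=e^{i\vartheta}(r_n+\rho_n\zeta)$, with $\zeta\in\mathbb D$. Let $U^\vartheta$ and $W^\vartheta$ be the resulting function $U$ and the Wronskian with respect to $\zeta$.

Write $\mathbb E$ for the average over $\vartheta$. Circle means of subharmonic functions increase with the radius, so for large $n$
$$\mathbb E\,\ell(U^\vartheta)\ge\Lambda_n/2,\qquad\mathbb E\langle U^\vartheta\rangle_{\mathbb D}\le16\Lambda_n,\qquad\mathbb E\langle\log|W^\vartheta|\rangle_{B^+}\ge-2k\Lambda_n .$$
By the submean inequality and Cauchy's estimates, there is an absolute constant $C_0$ such that, for large $n$,
$$Q(\vartheta):=C_0\langle U^\vartheta\rangle_{\mathbb D}+\Lambda_n-k^{-1}\langle\log|W^\vartheta|\rangle_{B^+}\ge0 .$$
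Comparing averages, we find an absolute constant $C$ and angles $\vartheta=\vartheta_n$ with
$$\langle U^\vartheta\rangle_{\mathbb D}+Q(\vartheta)+\Lambda_n\le C\,\ell(U^\vartheta).$$
The rescaled functions then satisfy all three conditions of Proposition 6. This is a contradiction when $k$ is the integer that the proposition gives for $C$. ∎

## 4. Proof of Theorem B

### 4.1 The quotient

Quotients of the following kind are used in [7, 13]. Write $x\sim y$ if $(x,y)$ lies on an irreducible component of the curve $\{g(x)=g(y)\}$ on which $f^n(x)\equiv f^n(y)$ for some $n$. Equivalently, there are nonconstant holomorphic germs $\alpha,\beta$ at $0$ with
$$\alpha(0)=x,\quad\beta(0)=y,\quad g\circ\alpha=g\circ\beta,\quad f^n\circ\alpha=f^n\circ\beta .$$
Reparametrizing germs shows that $\sim$ is transitive. It is a closed relation, since the components of the curve form a locally finite family. The saturation of an open set is open. Hence $X=\mathbb C/{\sim}$ is Hausdorff.

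In a local coordinate in which $g=\mathrm{const}+z^e$, the relation is given by a group of roots of unity, of order $e'$ say. The functions $z^{e'}$ give $X$ a complex structure. The projection $q:\mathbb C\to X$ is holomorphic, and $g=G\circ q$ with $G$ holomorphic. So $X$ is neither hyperbolic nor compact, and therefore $X\cong\mathbb C$ or $\mathbb C^*$.

Since $g\circ f=h\circ g$, the map $f$ respects $\sim$. It induces a holomorphic map $f_1:X\to X$ with $G\circ f_1=h\circ G$. Assertion 1 holds by construction.

If $X=\mathbb C^*$ and $G$ has a removable singularity at a puncture, say $0$, we add $0$ to $X$. Then $f_1$ extends as well: a pole or essential singularity at $0$ would make $G\circ f_1=h\circ G$ unbounded there. So we may assume that
$$G\text{ is unbounded near each point of }\widehat{\mathbb C}\setminus X.\tag{8}$$

Call a value *generic* if it is neither a critical value of $g$ nor the image under $G$ of an added point. All but countably many values are generic. At a generic value $\zeta$, each point of $G^{-1}(\zeta)$ determines a holomorphic branch of $G^{-1}$. This branch has the form $q\circ x$, where $x$ is a branch of $g^{-1}$.

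### 4.2 Continuation and growth

By Gross's star theorem [12], each germ of $g^{-1}$ continues along almost every ray from its base point. So finitely many branches $x_1,\dots,x_j$ at one point can be continued simultaneously along a polygonal path arbitrarily close to any given path from that point.

Let $\Gamma$ be the Riemann surface of their simultaneous continuation. Its projection to the plane is open and dense. Moreover:

> **(9)** In every round annulus, both the projection of $\Gamma$ and $x_1(\Gamma)$ contain a closed curve that separates the boundary circles. This curve is the image of a compact subset of $\Gamma$.

For the projection, approximate a path that goes round the annulus and crosses itself transversally. For $x_1$, choose such a path avoiding the critical points of $g$, and approximate its image under $g$. Since Julia sets contain continua, it follows that $x_1(\Gamma)$ meets $J(f)$ and the projection of $\Gamma$ meets $J(h)$.

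After a translation we may assume that $0$ is a periodic point of $f$. Put $M_n(R)=M(R,f^n)$, always taking $R$ so large that $\mathbb D_R$ meets $J(f)$. Then $M_n(R)\to\infty$.

Bohr's theorem [9] says that if $\varphi$ is entire and $\varphi(0)=0$, then $\varphi(\mathbb D_{2R})$ contains a circle about $0$ of radius at least an absolute constant times $M(R,\varphi)$. Apply it to $f^n-f^n(0)$, noting that $f^n(0)$ is bounded. With $R'=M(2R,f)$ we get, for some $c>0$ and all large $n$,
$$M_n(R')\ge M_{n+1}(2R)\ge M(cM_n(R),f).\tag{10}$$
Since $f$ is transcendental, it follows that
$$\log M_n(R')/\log M_n(R)\to\infty.\tag{11}$$

### 4.3 Linear relations among branches

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. "For most $n$" means for a set of $n$ belonging to $\mathcal U$. A sequence $(\Phi_n)$ of holomorphic functions on a connected Riemann surface is called

* *moderate* if for each compact $K$ there is $R$ with $\sup_K|\Phi_n|\le M_n(R)$ for most $n$;
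* *negligible* if for each compact $K$ and each $R$ we have $\sup_K|\Phi_n|\le1/M_n(R)$ for most $n$.

By (11), the moderate sequences form a ring in which the negligible ones form an ideal. Both classes are closed under differentiation. Moderate sequences of constants modulo negligible ones form a field $\mathbb K$. The two-constants theorem and (11) show that *a moderate sequence that is negligible on some disc is negligible everywhere*.

For a branch $x$ of $g^{-1}$ at $\zeta$, let $[x]$ be the class of $(f^n\circ x)_n$ modulo sequences negligible near $\zeta$. These classes lie in a vector space over $\mathbb K$. Since $(f^n\circ x)_n$ is moderate wherever $x$ is holomorphic, linear relations among the classes persist under simultaneous continuation.

**Lemma 8.** *For branches at a common point:*

*(a) $[x]=[x']$ if and only if $q\circ x=q\circ x'$.*

*(b) Any $k$ classes are linearly dependent, where $k$ is as in Theorem 7.*

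*Proof.* (a) Suppose $q\circ x=q\circ x'$. Then the germ $(x,x')$ lies in one of the countably many components that define $\sim$. So $f^n\circ x=f^n\circ x'$ for large $n$.

Conversely, suppose that $f^n\circ x-f^n\circ x'$ is negligible, on the surface $\Gamma$ of the pair. Choose a relatively compact open set $V\subset\Gamma$ such that $x(V)$ meets $J(f)$. Choose $b$ with $g'(b)\ne0$ and points $p_n\in V$ with $f^n(x(p_n))=b$ for large $n$. For most $n$, the point $f^n(x'(p_n))$ lies in a fixed disc about $b$ on which $g$ is injective. Since $g\circ f^n\circ x=g\circ f^n\circ x'$, we get $f^n\circ x=f^n\circ x'$ near $p_n$, and hence on $\Gamma$. Thus $q\circ x=q\circ x'$.

(b) Lift $F_{j,n}=f^n\circ x_j$ to the universal cover $\mathbb D_\varrho$ of $\Gamma$. These functions satisfy (4). For each $r$ there is $R$ with $I_n(r)\le\log M_n(R)$ for large $n$. Conversely, by (9), the maximum principle and Poisson's inequality, for each $R$ there are $r<\varrho$ and $c>0$ with $I_n(r)\ge c\log M_n(R)$.

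By (11), Theorem 7 applies. It shows that, for every $R$, the mean of $\log|W_n|$ on a fixed small circle is eventually below $-\log M_n(R)$. As $W_n$ is moderate, Poisson's inequality shows that it is negligible.

Work in a small disc about the base point. Let $W^{(j)}$ be the Wronskian of $F_1,\dots,F_j$, and take the least $j$ for which it is negligible. By (9), $[x_1]\ne0$, so $j\ge2$. By Cartan's minimum modulus estimate there are concentric circles, with radii in a fixed interval $[\rho,2\rho]$, on which $|W^{(j-1)}|\ge1/M_n(R)$ for some $R$ and most $n$.

Along these circles solve
$$F_j^{(l)}=\sum_{i<j}b_iF_i^{(l)},\qquad0\le l\le j-2 .$$
Differentiation shows that $\sum_i b_i'F_i^{(l)}$ equals $0$ for $l<j-2$, and equals $W^{(j)}/W^{(j-1)}$ for $l=j-2$. By Cramer's rule, the $b_i$ have moderate size and the $b_i'$ have negligible size on the circles.

Let $c_i$ be the value of $b_i$ at one point of the circle. Then $F_j-\sum c_iF_i$ has negligible size on the circles, and hence inside them. So $[x_j]=\sum_{i<j}c_i[x_i]$. ∎

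By (a), we may define $[y]=[x]$ for each branch $y=q\circ x$ of $G^{-1}$ at a generic value. Linear relations persist under simultaneous continuation of branches of $G^{-1}$ between generic values. Indeed, continue their lifts $x$ along a sufficiently close path, and apply (a) at its endpoint.

Let $d(\mathcal U)$ be the largest number of independent classes at a generic value, so $1\le d(\mathcal U)<k$. **Choose $\mathcal U$ so that $d=d(\mathcal U)$ is minimal.** Call an independent $d$-tuple of branches a *basis*. It spans the classes of all branches at its base point.

Let $\mathcal U^+$ be the image of $\mathcal U$ under $n\mapsto n+1$. By (10), $(\Phi_n)$ is moderate or negligible for $\mathcal U^+$ exactly when $(\Phi_{n+1})$ is so for $\mathcal U$.

Since $d(\mathcal U^+)\ge d$, there are branches $x_1,\dots,x_d$ at a generic value $\zeta$ that are independent for $\mathcal U^+$. Move $\zeta$ slightly so that $h'(\zeta)\ne0$ and $h(\zeta)$ is also generic. Using the local inverse of $h$, we conclude that
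$$y_i=q\circ f\circ x_i\circ h^{-1}\qquad(1\le i\le d)\tag{12}$$
is a basis at $h(\zeta)$ for $\mathcal U$.

### 4.4 The Galois closure

Let $Y$ be the normalization of the irreducible component of
$$\{G(z_1)=\dots=G(z_d)\}\subset X^d$$
that contains the germ $(y_1,\dots,y_d)$. Let $\pi:Y\to\mathbb C$ be the common value of the $G(z_i)$. Call $p\in Y$ generic if $\pi(p)$ is generic. Such a point corresponds to a continuation of (12), and hence to a basis. By §4.2, $\pi(Y)$ is open and dense and meets $J(h)$.

**Lemma 9.** *If $p\in Y$ is generic and $y$ is a branch of $G^{-1}$ at $\pi(p)$, then the germ $y\circ\pi$ extends to a holomorphic map $Y\to X$.*

*Proof.* Append $y$ to the tuple at $p$. Let $Y'$ be the normalization of the corresponding component in $X^{d+1}$, with projection $P:Y'\to Y$.

The class $[y]$ is a linear combination of the first $d$ classes, and this relation persists on $Y'$. By Lemma 8(a), the first $d$ branches therefore determine the last one. So $P$ is injective over generic points. Being open, it is injective everywhere, and we regard $Y'$ as an open subset of $Y$.

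The map $Y'\to X^{d+1}$ is proper. So the last coordinate $z_{d+1}$ leaves every compact subset of $X$ as we approach a boundary point of $Y'$ in $Y$. Put $\varphi=z_{d+1}$ if $X=\mathbb C$, and $\varphi=z_{d+1}+1/z_{d+1}$ otherwise.

By Radó's theorem, $1/\varphi$ extended by zero is holomorphic near any such boundary point. So that point is isolated in $Y\setminus Y'$, and $z_{d+1}$ extends meromorphically to it with a value in $\widehat{\mathbb C}\setminus X$. Since $G(z_{d+1})=\pi$ is bounded nearby, this contradicts (8). Hence $Y'=Y$. ∎

Let $p,p'$ lie over the same generic value. Apply Lemma 9 at $p$ to the $d$ branches given by $p'$. This yields a holomorphic map $\gamma:Y\to Y$ with $\pi\circ\gamma=\pi$ and $\gamma(p)=p'$. Exchanging $p$ and $p'$ gives its inverse. Thus
$$\mathcal D=\{\gamma\in\operatorname{Aut}Y:\pi\circ\gamma=\pi\}$$
*acts transitively on each generic fibre of $\pi$.*

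Next choose a generic point $p$ with $\pi(p)$ close to the value $\zeta$ in (12). By Lemma 9, the germs $q\circ x_i\circ\pi$ extend to maps $\sigma_i:Y\to X$. By (12), the map $(f_1\circ\sigma_1,\dots,f_1\circ\sigma_d)$ takes values in the component that defines $Y$. So it lifts to a holomorphic map $\tilde f:Y\to Y$. If $\sigma:Y\to X$ denotes the first coordinate, then
$$\pi\circ\tilde f=h\circ\pi,\qquad\sigma\circ\tilde f=f_1\circ\sigma_1 .$$

*The surface $Y$ is not hyperbolic.* Suppose it is. Take distinct generic values $\zeta_1,\zeta_2\in\pi(Y)$ that are not exceptional for $h$. The group $\mathcal D$ acts by isometries, transitively on $\pi^{-1}(\zeta_1)$. So the two fibres are at a positive hyperbolic distance from each other.

Choose a disc $\Delta\subset Y$, of diameter smaller than this distance, such that $\pi(\Delta)$ meets $J(h)$. For large $n$ the set $h^n(\pi(\Delta))$ contains $\zeta_1$ and $\zeta_2$. Then $\tilde f^n(\Delta)$ meets both fibres, contradicting the Schwarz–Pick lemma.

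As $Y$ is noncompact, it is $\mathbb C$ or $\mathbb C^*$. By Picard's theorem there are generic points $p,p'$ with $\sigma_1(p)=\sigma(p')$. If $\gamma\in\mathcal D$ sends $p$ to $p'$, then $\sigma_1=\sigma\circ\gamma$. Replacing $\tilde f$ by $\tilde f\circ\gamma^{-1}$ gives $\sigma\circ\tilde f=f_1\circ\sigma$.

Finally, lift everything to the universal cover $\mathbb C$. Then $\pi=G\circ\sigma$ is a nonconstant entire function, and its group of affine symmetries is transitive on generic fibres. The linear parts of these symmetries are roots of unity. The translations among them form a discrete group, which has rank at most one by Liouville's theorem.

So the group is conjugate to a finite rotation group, to $\langle z+2\pi i\rangle$, or to $\langle z+2\pi,-z\rangle$. The quotient maps are $z^e$, $\exp z$ and $\cos z$. The function that $\pi$ induces on the quotient is injective, and hence affine, after replacing $z$ by $-z$ in the exponential case if necessary. This proves Theorem B. ∎

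## 5. Proof of Theorem A and the Corollary

Suppose an open set $V$ meets $J(f)$. Then $\bigcup_nh^n(g(V))=g\bigl(\bigcup_nf^n(V)\bigr)$ has finite complement, so $g(V)$ meets $J(h)$. Hence $g(J(f))\subset J(h)$.

For the converse, use Theorem B and put $\pi=G\circ\sigma$. We have $\pi\circ\tilde f=h\circ\pi$, and $\tilde f$ is nonlinear because $h$ is transcendental. We claim that
$$\pi^{-1}(J(h))\subset J(\tilde f).\tag{13}$$
After an affine conjugation of $h$, there are three cases.

* If $\pi=z^e$, then (13) holds because normality descends through a rational map.
* If $\pi=\exp$, then (13) is Bergweiler's theorem.
* If $\pi=\cos$, then $\tilde f(z+2\pi)=\pm\tilde f(z)+2\pi j$ for a fixed sign and integer $j$. Hence $\tilde f(z+4\pi)-\tilde f(z)\in4\pi\mathbb Z$, and $\tilde f$ descends through $v=e^{iz/2}$ to a self-map of $\mathbb C^*$. The rational map $(v^2+v^{-2})/2$ semiconjugates this self-map to $h$. The two preceding arguments together give (13).

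Let $g(z)\in J(h)$, and let $V$ be an open neighbourhood of $z$. The set $J(h)$ is perfect and $\sigma$ omits at most one point of $X$. So the open set $\sigma^{-1}(q(V))$ meets $\pi^{-1}(J(h))$. By (13), its forward orbit under $\tilde f$ has finite complement.

Applying $\sigma$, we see that $\bigcup_nq(f^n(V))$ has finite complement in $X$. It therefore meets the infinite set $q(J(f))$. So $q(f^n(z'))=q(y)$ for some $n$, some $z'\in V$ and some $y\in J(f)$. By assertion 1 of Theorem B, $f^{n+m}(z')=f^m(y)$ for some $m$, and hence $z'\in J(f)$. Since $V$ was arbitrary, $z\in J(f)$. This proves Theorem A. ∎

*Proof of the Corollary.* If $f,g$ are entire, Theorem A with $h=f$ shows that $g$ maps the Fatou set of $f$ into itself. Montel's theorem gives $J(g)\subset J(f)$, and symmetry gives equality.

If $f,g$ are self-maps of $\mathbb C^*$, lift them through $\exp$ to transcendental entire functions $\hat f,\hat g$. Then $\hat g\circ\hat f=(\hat f+2\pi ij)\circ\hat g$ for some integer $j$. By Bergweiler's theorem, both $\hat f$ and $\hat f+2\pi ij$ have Julia set $\exp^{-1}(J(f))$. Theorem A now gives $g^{-1}(J(f))=J(f)$ in $\mathbb C^*$, and we conclude as before.

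Commuting meromorphic functions have the same poles [8]. Suppose $f\in\mathcal P$, with pole $0$. Then $f\circ g=g\circ f$ has no poles, so $g$ omits $0$. Thus both are self-maps of $\mathbb C^*$, and the previous case applies. If the functions have poles and neither lies in $\mathcal P$, the equality of the Julia sets is Tsantaris's theorem [15]. ∎

## 6. Proof of Theorem C

The construction is modelled on Lavaurs limits in parabolic implosion. For real $c$ put
$$\tau_c(z)=z+c,\qquad e_c(z)=z+\exp\bigl(-(z-c)^2\bigr).$$
On each bounded set, $e_c-\mathrm{id}=O(\exp(-c^2/2))$. Hence any composition of maps $e_c$ for which $\sum\exp(-c^2/2)$ is sufficiently small is close to the identity on that set, together with its derivative.

It follows that, for real $\beta\ne0$, the infinite composition
$$E_{c,\beta}=\cdots\circ e_{c-\beta}\circ e_c\circ e_{c+\beta}\circ\cdots$$
converges to an entire function. It commutes with $\tau_\beta$. It is transcendental, being a composition of $e_c$ with two nonconstant entire functions. For real $\alpha$, call the commuting pair $(\tau_\alpha\circ E_{c,\beta},\,\tau_\beta)$ a *model pair*.

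**Lemma 10.** *For each model pair $(a,\tau_\beta)$ there are model pairs $(b_N,\tau_{\gamma_N})$ such that $b_N\to\tau_\beta$ and $\tau_{\gamma_N}\circ b_N^{2N}\to a$ locally uniformly as $N\to\infty$.*

*Proof.* Write $a=\tau_\alpha\circ E_{c,\beta}$. Put $\gamma=\alpha-2N\beta$ and $b_N=\tau_\beta\circ E_{c+N\beta,\gamma}$. For large $N$ we have $|c+N\beta+j\gamma|\ge|2j-1|N|\beta|/2$ for all $j\in\mathbb Z$. So $b_N\to\tau_\beta$.

Moving the translations to the left gives
$$\tau_\gamma\circ b_N^{2N}=\tau_\alpha\circ E_{c-(N-1)\beta,\gamma}\circ\cdots\circ E_{c+N\beta,\gamma}.$$
The factors on the right have centres $c+i\beta+j\gamma$, with $-N<i\le N$ and $j\in\mathbb Z$. Those with $j=0$ form a truncation of $E_{c,\beta}$, in the correct order. For large $N$ the other centres have modulus at least $|j|N|\beta|/2$, so their total contribution tends to zero on each bounded set. The limit is therefore $a$. ∎

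We construct positive integers $N_1,N_2,\dots$ inductively. At stage $j$ we have functions $\varphi_0,\dots,\varphi_{j+1}$ such that $(\varphi_j,\varphi_{j+1})$ is a model pair and
$$\varphi_{i-1}=\varphi_{i+1}\circ\varphi_i^{2N_i}\qquad(1\le i\le j).\tag{14}$$
All these functions commute. At stage $0$ take any model pair.

To pass to stage $j+1$, apply Lemma 10 to $(\varphi_j,\varphi_{j+1})$ with $N=N_{j+1}$ large. Take $(b_N,\tau_{\gamma_N})$ as the new pair $(\varphi_{j+1},\varphi_{j+2})$, and redefine the earlier functions by (14). This changes $\varphi_0,\dots,\varphi_{j+1}$ by as little as we wish on $\mathbb D_{j+1}$.

Choose the changes so small that each $\varphi_i$ converges to an entire function that is not affine. This is possible because $\varphi_i$ is transcendental at stage $i$ and the affine functions form a closed set.

The limits, still denoted $\varphi_i$, commute and satisfy (14) for all $i$. If one of them were a polynomial, then by (14) all later ones would be polynomials of strictly decreasing degrees. So they are all transcendental.

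Let $\theta=[0;2N_1,2N_2,\dots]$. Define $\theta_0=1$, $\theta_1=\theta$ and $\theta_{i-1}=2N_i\theta_i+\theta_{i+1}$. By the theory of continued fractions, each pair $(\theta_i,\theta_{i+1})$ is a basis of $\mathbb Z+\theta\mathbb Z$ consisting of positive numbers. Moreover, every positive element can be written as $t=m\theta_i+n\theta_{i+1}$ with $m,n\ge0$ once $i$ is large. Put
$$f_t=\varphi_i^m\circ\varphi_{i+1}^n .$$
By (14) and commutativity, this does not depend on $i$, and $f_s\circ f_t=f_{s+t}$. ∎
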